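# Positive Traces on Finite W-Algebras and Unitary Star-Products on Slodowy Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nilpotent Slodowy variety, in every complex semisimple Lie algebra, carries an even unitary short star-product. This confirms the prediction of Beem, Peelaers and Rastelli for this class of hyperKähler cones. It follows from a descent theorem: every spherical unitary representation of a complex semisimple group gives a nonzero nonnegative twisted trace on the finite W-algebra of each nilpotent element in its associated variety. In particular, we obtain positive traces on quantized Kleinian singularities of all types for a region of parameters which in type A is the open strip of Etingof, Klyuev, Rains and Stryker. The trace is extracted from the behavior at infinity of a Hilbert space valued Whittaker function. The main step is a lower bound for this function, proved by a Carleman estimate.

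## 1 Introduction

Beem, Peelaers and Rastelli [BPR] argued that the Higgs branch of a 3-dimensional $\mathcal N=4$ superconformal field theory carries a star-product with three special properties. It is *short*: the product of functions of degrees $m$ and $n$ has no terms of degree below $|m-n|$. It is *even*. And it is *unitary*: its constant term defines a positive definite Hermitian form. One expects such a star-product on every hyperKähler cone. For general symplectic singularities, even the existence of a short one is listed as an open problem in [XZ].

Using an idea of Kontsevich, Etingof and Stryker [ES] translated the question into one about twisted traces on filtered quantizations. Etingof, Klyuev, Rains and Stryker [EKRS] then found all positive traces for Kleinian singularities of type A. They asked for a theory in higher dimensions, and proposed to view it as an extension of the theory of unitary representations of complex groups.

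Positive traces have since been classified for some quantizations of type D [KV] and for abelian Coulomb branches [K1]. The integral formulas coming from gauge theory are studied in [DPY, Ga, GHRWZ, K2, Z]. For normalized nilpotent orbit closures, positivity follows from the unitarity of unipotent representations, proved in general by Davis and Mason-Brown [DM].

We consider *Slodowy varieties*. These are the connected components of the normalization of $S\cap\overline{\mathbb O}$, where $\mathbb O$ is a nilpotent orbit in a semisimple Lie algebra $\mathfrak g$ and $S$ is the Slodowy slice at some $e\in\overline{\mathbb O}$. They are hyperKähler cones [Kr], and they arise as Higgs branches of the theories of Gaiotto and Witten [GW]. They are quantized by quotients of the finite W-algebra $\mathcal W$ of $e$. Traces on $\mathcal W$ were studied by physical methods in [DG]. In general these varieties have no symplectic resolution, no Hamiltonian symmetry and no known gauge theory presentation, so the methods above do not apply to them.

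An ideal $I\subset U=U(\mathfrak g)$ determines a quotient $\mathcal W_I$ of $\mathcal W$. The compact conjugation $\rho$ of $\mathfrak g$ determines a conjugation $\rho_e$ of $\mathcal W$. Both are defined in Section 2.2.

**Theorem 1.1.** *Let $I\subset U$ be a proper $\rho$-stable ideal containing a maximal ideal of the center. Suppose that $U/I$ has a positive trace, i.e., is a spherical unitary representation. Let $\overline{\mathbb O}$ be its associated variety and let $e\in\overline{\mathbb O}$.*

1. *The algebra $\mathcal W_I$ has a nonzero twisted trace $T$ with $T(a\rho_e(a))\ge0$ for all $a$.*
2. *If $\mathcal W_I$ is a domain, or if $U/I$ is a quantization of $\mathbb C[\mathbb O]$, then $T$ can be chosen with $T(a\rho_e(a))>0$ for all $a\neq0$.*

**Theorem 1.2.** *Every Slodowy variety has an even short star-product which is unitary with respect to $\rho_e$.*

As in [Ga], we look for a $\mathcal W$-module with an inner product, in which $\mathcal W$ commutes with its adjoints, and for a vector $\Omega$ with $w^*\Omega=\rho_e(w)\Omega$. The module is a generalized Whittaker quotient of the given representation. The image of the spherical vector does not satisfy the required equation, but the images of its translates by $t^{-h/2}$ satisfy it asymptotically as $t\to\infty$. They decay like $\mathrm e^{-t}$, up to a power of $t$. The main difficulty is to show that they decay no faster.

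The theorems concern existence only. We do not classify the positive traces, and we do not identify our trace with the one predicted by physics. The problem for an arbitrary hyperKähler cone remains open.

**Remark 1.3.** Section 3 is preparatory and adapts known techniques: regularized Fourier coefficients of matrix coefficients (cf. [LM]), the rescaling of Mœglin and Waldspurger [MW], and microlocalized vectors (cf. [NV]). Section 4 follows the tradition of Agmon's upper bounds and of the lower bounds of Froese and Herbst [FH]. Our weight is modeled on the Gaussian weight for the heat operator [Es].

Section 2 contains the algebraic preliminaries. In Section 3 we construct the Hilbert space on which $\mathcal W$ acts, and in Section 4 we estimate the Whittaker function. Section 5 proves the two theorems and gives examples.

## 2 Finite W-algebras and twisted traces

### 2.1 Twisted traces

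Let $\mathcal A$ be an algebra with an antilinear automorphism $\rho$, and let $s=\rho^2$. A *twisted trace* is a linear functional with $T(ab)=T(bs(a))$. It is *nonnegative* if $T(a\rho(a))\geq0$ for all $a$, and *positive* if the inequality is strict for $a\ne0$. The kernel of the form $T(a\rho(b))$ is a two-sided ideal. So a nonzero nonnegative trace on a simple algebra is positive.

Suppose that $\mathcal A$ is a filtered quantization, $\rho$ preserves the filtration, and $\operatorname{gr}s=(-1)^d$ in degree $d$. A positive trace splits the filtration orthogonally, and this gives a unitary short star-product on $\operatorname{gr}\mathcal A$. The star-product is even if $T$ is invariant under an antiautomorphism $\sigma$ with $\sigma^2=s$ and $\operatorname{gr}\sigma=\mathrm i^d$ [ES, Section 3].

### 2.2 W-algebras and their conjugation

Let $G$ be the adjoint group of $\mathfrak g$, let $K=G^\rho$, and let $\mathfrak p=\mathfrak g^{-\rho}$. We may assume $e\ne0$. After conjugation, $e$ lies in an $\mathfrak{sl}_2$-triple $e,h,f$ with $\rho(e)=-f$ and $\rho(h)=-h$. Scale the Killing form so that $(h,h)=1$, and put $|x|^2=-(x,\rho x)$. Then $|e|^2=\frac12$.

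Let $\mathfrak g_j$ be the eigenspaces of $\operatorname{ad}h$, and set
$$\chi=(e,\cdot),\qquad \mathfrak n=\bigoplus_{j\le-2}\mathfrak g_j,\qquad \mathfrak n'=\mathfrak n\oplus\mathfrak g_{-1},\qquad \mathfrak n_\chi=\{x-\chi(x):x\in\mathfrak n\}.$$
Let $N,N',G_0$ be the connected subgroups with Lie algebras $\mathfrak n,\mathfrak n',\mathfrak g_0$. Let $Q$ be the identity component of the centralizer of the triple.

The finite W-algebra is $\mathcal W=(U/\mathfrak n_\chi U)^{N'}$. With the Kazhdan filtration, $\deg\mathfrak g_j=j+2$, it quantizes $S=e+\mathfrak g^f$ [GG]. Put
$$\jmath=\exp\big(\tfrac\pi2(f-e)\big),\qquad \rho_e=\operatorname{Ad}(\jmath)\circ\rho .$$
Then $\rho_e$ fixes $e,h,f$, so it acts on $\mathcal W$. Its square is $s=(-1)^{\operatorname{ad}h}$.

For an ideal $I$ with a central character, let $\mathcal W_I=(U/(I+\mathfrak n_\chi U))^{N'}$. We use three known facts.

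**(W1)** The map $\mathcal W\to\mathcal W_I$ is onto. A good $G$-stable filtration of $U/I$ induces a good filtration of $\mathcal W_I$ with $\operatorname{gr}\mathcal W_I=\operatorname{gr}(U/I)|_S$. See [Gi, Section 4] and [L2, Section 3].

**(W2)** Skryabin's equivalence for $\mathfrak g\oplus\mathfrak g$ sends a finitely generated $\mathcal W_I$-bimodule of Gelfand–Kirillov dimension $d$ to a finitely generated $U/I$-bimodule of dimension $d+\dim Ge$. See [L1, Sections 3.3 and 3.4].

**(W3)** The elements $ab-bs(a)$ span a subspace of finite codimension in $\mathcal W_I$. Indeed, this subspace contains the odd part and the commutators of the even part. The even part is a quotient of a quantization of a variety with finitely many symplectic leaves, so [ESc] applies.

We say that $U/I$ is a *quantization of $\mathbb C[\mathbb O]$* if it has a good $G$-stable algebra filtration whose associated graded algebra is $\mathbb C[\mathbb O]$, as an algebra over $\mathbb C[\mathfrak g]$.

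**Lemma 2.1.** *Let $I$ be a maximal ideal with associated variety $\overline{\mathbb O}\ni e$.*

1. *If $\mathcal W_I$ is a domain, then it is simple.*
2. *If $U/I$ is a quantization of $\mathbb C[\mathbb O]$, then $\mathcal W_I$ is a product of simple algebras which quantize the Slodowy varieties of $(\mathbb O,e)$. This filtration is preserved by every linear or antilinear (anti)automorphism that preserves the filtration induced from $\mathcal W$.*

*Proof.* The algebra $U/I\otimes(U/I)^{\rm op}$ is simple. By the Gabber–Joseph inequality [KL, Chapter 9], its nonzero finitely generated modules have dimension at least $\dim\mathbb O$. By (W2), every nonzero quotient of $\mathcal W_I$ has dimension at least $\dim\mathbb O-\dim Ge=\dim(S\cap\overline{\mathbb O})$. Passing to a proper quotient of a domain lowers the dimension. This proves (1).

In (2), $\operatorname{gr}\mathcal W_I$ is the algebra of functions on the normalization of $S\cap\overline{\mathbb O}$. The idempotents of degree $0$ split $\mathcal W_I$ into domains, and these are simple as above. Since $\operatorname{gr}\mathcal W_I$ is reduced, $\deg a=\lim\frac1k\deg(a^k)$. This limit is the same for all good filtrations, which gives the last claim. ∎

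### 2.3 The formal neighborhood of $e$

Let $\mathcal U$ be the $\mathbb C[\hbar]$-algebra generated by $\mathfrak g$ with relations $xy-yx=\hbar^2[x,y]$. It has the Kazhdan grading, with $\deg\hbar=1$. For $t>0$, let $u^{(t)}\in U$ be the image of $u\in\mathcal U$ under $x\mapsto x/t$, $\hbar\mapsto t^{-1/2}$. Put $a_t=t^{-h/2}\in G$. Then
$$\operatorname{Ad}(a_t)u^{(t)}=t^{-d/2}u^{(1)}\qquad\text{if }\deg u=d.\tag{2.1}$$

For $\xi\in\mathfrak g$, let $\mathfrak m_\xi\subset\mathcal U$ be the ideal generated by $\hbar$ and all $x-(\xi,x)$. Let $\widehat{\mathcal U}$ be the completion at $\mathfrak m_e$. A *truncation* of an element of $\widehat{\mathcal U}$ is an element of $\mathcal U$ congruent to it modulo a sufficiently high power of $\mathfrak m_e$. Truncations of homogeneous elements are taken homogeneous.

Among the generators of $\mathfrak m_e$, only those in $\mathfrak n_\chi$ have degree $\le0$. So elements of a given degree in a high power of $\mathfrak m_e$ lie in $\mathfrak n_\chi\mathcal U\cap\mathcal U\mathfrak n_\chi$. Let $\mathcal C_d$ be the space of elements of $\widehat{\mathcal U}$ of degree $d$ that commute with $\mathfrak n'$. Truncating $\hat w\in\mathcal C_d$ and setting $\hbar=1$ gives a well-defined *class* $w\in\mathcal W_{\le d}$.

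Let $\mathbb A$ be the homogenized Weyl algebra of the symplectic space $E=\mathfrak g/\mathfrak g^e$, and let $\mathcal W_\hbar$ be the Rees algebra of $\mathcal W$. Losev's decomposition theorem ([L1, Section 3.3], [L2, Section 2]) identifies $\widehat{\mathcal U}$ with the completion of $\mathbb A\otimes_{\mathbb C[\hbar]}\mathcal W_\hbar$, compatibly with the Kazhdan grading.

We introduce a second grading, by *weight*. The elements of $E$ and $\hbar$ have weight $1$, and on $\mathcal W_\hbar$ weight equals degree. Let $\mathsf F^k\subset\widehat{\mathcal U}$ consist of the elements of weight $\geq k$. The *symbol* of an element of $\mathsf F^k$ is its class modulo $\mathsf F^{k+1}$. We have $\hbar^{-2}[\mathsf F^k,\mathsf F^l]\subset\mathsf F^{k+l-2}$. For $x\in\mathfrak g$, the symbol of $x-\chi(x)\in\mathsf F^1$ is the image of $x$ in $E$.

Call $\hat w\in\mathcal C_d$ *good* if it lies in $\mathsf F^d$ and its symbol lies in $1\otimes\mathcal W_\hbar$.

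**Lemma 2.2.** *Every element of $1\otimes\mathcal W_\hbar$ of degree $d$ is the symbol of a good element of $\mathcal C_d$. Every element of $\mathcal W_{\le d}$ is the class of a good element of $\mathcal C_d$.*

*Proof.* Let $\operatorname{ad}_x=\hbar^{-2}[x,\cdot]$ for $x\in\mathfrak n'$. On symbols these operators act by constant vector fields on $\mathbb A\cong S(E)[\hbar]$. The field of $x$ is nonzero for $x\neq0$, since $\mathfrak n'\cap\mathfrak g^e=0$.

Suppose that $u$ has degree $d$ and $\operatorname{ad}_xu\in\mathsf F^{k-1}$ for all $x\in\mathfrak n'$. For $u\in1\otimes\mathcal W_\hbar$ this holds with $k=d+1$. By the Jacobi identity, the symbols of the $\operatorname{ad}_xu$ form a closed 1-form along $\mathfrak n'$. By the Poincaré lemma, we can correct $u$ by an element of $\mathsf F^k$ of degree $d$ so that $\operatorname{ad}_xu\in\mathsf F^k$. Iterating proves the first claim.

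By the PBW theorem, the symbols of elements of $\mathfrak n_\chi\widehat{\mathcal U}$ lie in $\mathfrak n\mathbb A\otimes\mathcal W_\hbar$. So a good element with zero class has zero symbol. The second claim follows by comparing dimensions. ∎

Now adjoin central formal variables $y_i$ of weight $1$, indexed by a basis $x_i$ of $\mathfrak g$. Put
$$\mathcal R=\widehat{\mathcal U}[[y_i]],\qquad \mathbf y=\sum y_ix_i,\qquad \Gamma=\operatorname{Ad}\big(\exp(\mathbf y)\exp(e)\big)\in\operatorname{Aut}\mathcal R .$$

**Lemma 2.3.**

1. *If $\hat w\in\mathcal C_d$ is good, then $\Gamma\hat w-\hat w\in\mathsf F^{d+1}$.*
2. *Modulo $\mathfrak n_\chi\mathcal R+\mathcal R\,\Gamma(\mathfrak n_\chi)+\mathsf F^{k+1}$, the space $\mathsf F^k$ is spanned by the products $\hbar^ay^\alpha z_1\cdots z_l\hat w$ of total weight $k$, where $z_i\in\mathfrak g_{-1}$ and $\hat w$ is good.*

*Proof.* 1. The automorphism $\Gamma$ is the product of the exponentials of $\hbar^{-2}[\mathbf y-\chi(\mathbf y),\cdot]$ and $\hbar^{-2}[e,\cdot]$. Both $\mathbf y-\chi(\mathbf y)$ and $e$ lie in $\mathsf F^2$, and their symbols lie in $\mathbb A[y_i]\otimes1$. For $e$, this is because $e\in\mathfrak g^e$ has degree $4$, while the weight $2$ part of $\mathcal W_\hbar$ has degree $2$. So $\Gamma$ preserves $\mathsf F$ and fixes the symbols in $1\otimes\mathcal W_\hbar$.

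2. By Lemma 2.2 and the PBW theorem for $\mathbb A$, it suffices to prove that
$$\mathfrak g=\mathfrak n'\oplus\operatorname{Ad}(\exp e)\,\mathfrak n\oplus\mathfrak g^e .$$
Realize an irreducible $\mathfrak{sl}_2$-summand of $\mathfrak g$ as the polynomials in $X$ of degree $\le n$, with $e=d/dX$. The three subspaces consist of the multiples of $X^a$, the multiples of $(X+1)^b$, and the constants, where $a+b=n+2$. Their dimensions add up to $n+1$. Suppose a multiple of $X^a$ differs from a multiple of $(X+1)^b$ by a constant. Its derivative has degree $<n$ and is divisible by $X^{a-1}(X+1)^{b-1}$, so it is zero. ∎

## 3 An analytic construction of positive forms

From now on $I$ and $e$ are as in Theorem 1.1. The unitary Harish-Chandra bimodule $U/I$ is semisimple, and it is generated by its one-dimensional space of $K$-invariants. So it is irreducible, and $I$ is maximal.

Let $\pi$ be the corresponding unitary representation of $G$, and let $\pi^\infty\supset U/I$ be its space of smooth vectors. This is a $U$-bimodule, with
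$$d\pi(x)v=xv-v\rho(x),\qquad \langle uv,v'\rangle=\langle v,v'\rho(u)\rangle .$$

### 3.1 A regularized integral

Put $\xi[x]=(\xi,x)-\overline{(\xi,x)}$. Then $\psi(\exp x)=\exp(e[x])$ is a unitary character of $N$. For $R\geq1$, $F\in C_c^\infty(N)$ and $v,v'\in\pi^\infty$, let
$$J_R(F;v,v')=\int_NF(n)\,\psi_R(n)^{-1}\langle\pi(n)v,v'\rangle\,dn,\qquad \psi_R(n)=\psi(a_Rna_R^{-1}).$$

Give the exponential coordinates along $\mathfrak g_{-j}$ the order $j$, and let $|n|$ be a homogeneous norm on $N$. Let $\mathcal S^m$ be the space of smooth functions with $\partial^\alpha F=O((1+|n|)^{m-\operatorname{ord}\alpha})$ for all $\alpha$. Let $\|v\|_{k,R}$ be the $k$-th Sobolev norm formed with the operators $R^{-1}d\pi(x)$.

**Lemma 3.1.** *For each $m$ there are $k$ and a continuous seminorm on $\mathcal S^m$ such that, for all $R\geq1$,*
$$|J_R(F;v,v')|\le\|F\|_{\mathcal S^m}\,\|v\|_{k,R}\,\|v'\|_{k,R}.$$
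*So $J_R$ extends to $\bigcup_m\mathcal S^m$, continuously for sequences that are bounded in some $\mathcal S^m$ and converge in $C^\infty(N)$.*

*Proof.* For $Z\in\mathfrak n$, let $\partial_Z$ be the holomorphic right-invariant vector field on $N$. Then
$$\psi_R(n)^{-1}\,(Z-R\chi(Z))\pi(n)v=\partial_Z\big(\psi_R(n)^{-1}\pi(n)v\big).\tag{3.1}$$
Let $x\in\mathfrak g_{j-2}$ with $j\geq2$. Write $\operatorname{Ad}_nx=\sum p_Z(n)Z$ in a homogeneous basis of $\mathfrak g$, and put $q_x(n)=\chi(\operatorname{Ad}_nx)$. Integration by parts gives
$$R\,J_R(q_xF;v,v')=J_R(F;xv,v')+\sum_{Z\in\mathfrak n}J_R(\partial_Z(p_ZF);v,v')-\sum_{Z\notin\mathfrak n}J_R(p_ZF;v,v'\rho(Z)).$$
The polynomial $q_x$ is homogeneous of order $j$. Each operation on $F$ on the right raises the order by at most $j-1$.

A common zero of all the $q_x$ fixes $e$, so it equals $1$. Hence every $F\in\mathcal S^m$ can be written as $F_0+\sum q_xF_x$, with $F_0$ supported in a fixed compact set and $F_x\in\mathcal S^{m-j}$. Thus the estimate for $m$ follows from the estimate for $m-1$. For $m\ll0$ it is trivial. ∎

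Put $\beta(v,v')=J_1(1;v,v')$. Let $\phi\in C_c^\infty(N)$ have $L^2$-norm $1$, and let $F(n)=\int\overline{\phi(n_1)}\phi(n_1n)\,dn_1$. Then $F(1)=1$ and $J_1(F;v,v)=\|\pi(\phi\psi^{-1})v\|^2$. The dilates of $F$ have the same form, are bounded in $\mathcal S^0$, and tend to $1$. So $\beta$ is positive semidefinite.

Let $H_0=\pi^\infty/\ker\beta$, let $H$ be its completion, and let $\ell:\pi^\infty\to H$ be the natural continuous map. Changes of variables in the integral give three properties:

- $\ell(\pi(n)v)=\psi(n)\ell(v)$ for $n\in N$. So $\ell$ kills $\mathfrak n_\chi\pi^\infty$ and $\pi^\infty\rho(\mathfrak n_\chi)$.
- The group $QN'$ preserves $\beta$, so it acts unitarily on $H$. Here we use that $\mathfrak g_j\cong\mathfrak g_j^*$ as $Q$-modules, so that $Q$ preserves $dn$.
- The form $J_R(1;v,v')$ is a positive multiple of $\beta(\pi(a_R)v,\pi(a_R)v')$.

### 3.2 The action of the W-algebra

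**Proposition 3.2.** *Let $u$ be a truncation of an element of $\mathcal C_d$, or an element of $\mathfrak g_{-1}$. Then $\beta(u^{(1)}v,v')=\beta(v,v'\rho(u^{(1)}))$.*

*Proof.* Write $\operatorname{Ad}_nu=u+\sum p_i(n)u_i$, where the $p_i$ are distinct monomials of order $m_i>0$. Then $u_i$ has degree $d-m_i$; in the second case $d=1$. The term $u$ gives the right side. We show that the other terms contribute zero.

Expand $u_i$ in PBW monomials $u'Z_1\cdots Z_k$, where $Z_l\in\mathfrak n_\chi$ and $u'$ is a monomial in $\hbar$ and $\bigoplus_{j\geq-1}\mathfrak g_j$. By (3.1), integration by parts turns the $Z_l$ into derivatives of $p_i$. Together they lower the order by $m_i+2k+\deg u'-d$. So the monomial contributes zero unless $2k+\deg u'\le d$.

For $u\in\mathfrak g_{-1}$ we have $k=1$, so this never happens. In general, this inequality bounds both $m_i$ and the length of the monomial in terms of $d$. But for bounded $m_i$, the element $u_i$ lies in a high power of $\mathfrak m_e$, because $\mathcal C_d$ commutes with $\mathfrak n$. So no such monomial occurs. ∎

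Thus $\mathcal W_I$ acts on $H_0$. The class $w$ of $u$ and its formal adjoint act by
$$w\,\ell(v)=\ell(u^{(1)}v),\qquad w^*\ell(v)=\ell(v\rho(u^{(1)})).\tag{3.2}$$
In particular, $w_1^*w_2=w_2w_1^*$. Let $\mathcal D$ be the algebra of operators on $H_0$ generated by $\mathcal W$, $\mathfrak g_{-1}$ and their adjoints.

We will use twice the following consequence of the Cauchy–Schwarz inequality. If $b$ belongs to a $*$-algebra of operators on a pre-Hilbert space and $\|v\|=1$, then
$$\|bv\|^{2m}\le\|(b^*b)^mv\|\qquad(m=1,2,4,\dots).\tag{3.3}$$

### 3.3 Nonvanishing

**Proposition 3.3.** *If $w\in\mathcal W_{\le d}$ acts by zero on $H_0$, then its image in $\mathbb C[S]_d$ vanishes on $S\cap\mathbb O$. In particular, $H\ne0$.*

*Proof.* Fix $\zeta\in S\cap\mathbb O$ and put $Z_x=R^{-1}d\pi(x)-\zeta[x]$.

*Step 1.* We find $\delta>0$ and smooth unit vectors $v_R$ such that, for all $k$,
$$\|Z_{x_1}\cdots Z_{x_k}v_R\|=O(R^{-\delta k/2})\qquad(R\to\infty).\tag{3.4}$$
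By the expansion of characters of Barbasch and Vogan [BV], there are $c\ne0$ and $l$ such that, for $\phi$ supported in a fixed ball,
$$r^{-\dim\mathbb O}\operatorname{tr}\int_{\mathfrak g}\phi(x)\pi(\exp(x/r))\,dx=c\int_{\mathbb O}\hat\phi+O(r^{-1}\|\phi\|_{C^l}).$$
Here $\hat\phi(\xi)=\int\phi(x)\exp(\xi[x])\,dx$, and $\mathbb O$ carries its invariant measure. Put
$$\Pi_R(\phi)=\int\phi(x)\exp(-R^\delta\zeta[x])\,\pi(\exp(R^{\delta-1}x))\,dx .$$
Choose $\phi$ with $\hat\phi\geq0$ and $\hat\phi(0)>0$. In the expansion of $\operatorname{tr}\Pi_R(\phi)$, the main term is at least $R^{-C\delta}$ in size, and the error is $O(R^{(l+1)\delta-1})$. So $|\operatorname{tr}\Pi_R(\phi)|\geq1$ for small $\delta$ and large $R$.

For $\delta\le\frac12$, integration by parts gives $Z_x\Pi_R(\phi)=R^{-\delta}\Pi_R(\phi')$, where $\phi'$ stays bounded in $C_c^\infty$ if $\phi$ does. Let $C_K\geq0$ be the Casimir operator of $K$. Then $(1+C_K)^{-m}$ has trace class for large $m$, so $\|(1+C_K)^m\Pi_R(\phi)\|$ is bounded below. Hence $\|\Pi_R(\phi_R)\|\geq R^{-C}$ for some bounded family $\phi_R$.

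This gives vectors $v$ with $\|v\|\geq\frac12R^{-C}$ and $\|Z_{x_1}\cdots Z_{x_k}v\|=O(R^{-\delta k})$. Normalizing them and applying (3.3), we obtain (3.4).

*Step 2.* Represent $w$ by $u\in\mathcal U$ of degree $d$. Let $\bar u$ be the polynomial on $\mathfrak g$ obtained by setting $\hbar=0$. For $\kappa\in C_c^\infty(G)$ supported near $1$ and for $y\in\mathfrak n$, put
$$M_R(y)=\int_G\kappa(g)\,\big\langle\pi(\exp y)\,u^{(R)}\pi(g)v_R,\ \pi(g)v_R\big\rangle\,dg .$$
By (3.4), $M_R(y/R)$ tends to $\int\kappa(g)\,\bar u(\operatorname{Ad}_g\zeta)\exp((\operatorname{Ad}_g\zeta)[y])\,dg$. We claim that, for all $k$,
$$|M_R(y)|\le C_k\Big((1+|y|)^C\big((R|y|)^{-1}+R^{-\delta/2}\big)\Big)^k.\tag{3.5}$$

Let $n=\exp y$. Then $M_R(y)$ is a sum of terms $M(\kappa,v)=\int\kappa(g)\langle\pi(g^{-1}ng)v,v_R\rangle\,dg$, with various $\kappa$ and $v=Z_{x_1}\cdots Z_{x_m}v_R$. Put $x_g=\operatorname{Ad}_g^{-1}(x-\operatorname{Ad}_n^{-1}x)$. Integration by parts along $g\mapsto\exp(sx)g$ gives
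$$\int\kappa(g)\big\langle\pi(g^{-1}ng)(\zeta[x_g]+Z_{x_g})v,v_R\big\rangle dg=-R^{-1}M(x\kappa,v).$$
The map $\operatorname{ad}\zeta$ is injective on $\mathfrak n$, and $(\exp(\operatorname{ad}y)-1)/\operatorname{ad}y$ has a polynomial inverse. So, as $x$ runs over a real basis of $\mathfrak g$,
$$\sum_x|\zeta[x_g]|\geq c\,|\operatorname{Ad}_n\operatorname{Ad}_g\zeta-\operatorname{Ad}_g\zeta|\geq c'|y|(1+|y|)^{-C}$$
for $g$ near $1$. Also, $x_g$ and all its derivatives in $g$ are $O(|y|(1+|y|)^C)$. Write $\kappa=\sum_x\zeta[x_g]\kappa_x$ and apply the identity to each $\kappa_x$. Repeating this $k$ times proves (3.5).

*Step 3.* Since $w$ acts by zero, (2.1) gives $J_R(1;u^{(R)}v,v')=0$ for all $v,v'$. Split the function $1$ by a cutoff at $|n|\sim R^\varepsilon$, with $\varepsilon$ small. The outer part is $O(R^{-\varepsilon m})$ in $\mathcal S^m$. By Lemma 3.1, for $v=v'=\pi(g)v_R$ it contributes $O(R^{-\infty})$.

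In the inner part, substitute $y/R$ for $y$. By (3.5) we may pass to the limit, and we get
$$\int_{\mathfrak n}\int_G\kappa(g)\,\bar u(\operatorname{Ad}_g\zeta)\exp\big((\operatorname{Ad}_g\zeta-\zeta)[y]\big)\,dg\,dy=0 .$$
The map $g\mapsto(\operatorname{Ad}_g\zeta-\zeta,\cdot)|_{\mathfrak n}$ is a submersion at $1$. By Fourier inversion, the left side is the integral of $\kappa(g)\bar u(\operatorname{Ad}_g\zeta)$ over its zero fiber, against a positive density. Since $\kappa$ is arbitrary, $\bar u(\zeta)=0$. ∎

## 4 Asymptotics of the Whittaker function

Fix a central idempotent $\iota\in\mathcal W_I$ that acts nontrivially on $H_0$, for example $\iota=1$. It commutes with $\iota^*$, so it acts by an orthogonal projection. It also commutes with $\mathcal D$ and with $QN'$. In this section and in Section 5.1 we replace $\ell$ by $\iota\ell$.

### 4.1 The differential equation

Give $G/K$ the invariant metric with norm $2|x|$ on $\mathfrak p$. Put
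$$\mathfrak p_0=\mathfrak p\cap\mathfrak g_0,\qquad \mathfrak p'=\mathfrak p_0\cap h^\perp,\qquad G'=(K\cap G_0)\exp\mathfrak p',\qquad Y=G'/(K\cap G_0).$$
Let $\vartheta$ be the real Jacobian of the action of $G_0$ on $\mathfrak n'$.

The function $\ell(\pi(g)1)$ on $G/K$ is an eigenfunction of the Laplacian, with real eigenvalue. We write the Laplacian in horospherical coordinates $N'\times\{a_t\}\times Y$. It follows that
$$\Psi(t,g)=\vartheta(a_tg)^{-1/2}\,\ell(\pi(a_tg)1),\qquad t>0,\quad g\in Y,$$
satisfies the Toda-type equation
$$\big((t\partial_t)^2+\Delta_Y\big)\Psi=(t^2V+tB+c_0)\Psi .\tag{4.1}$$
Here $c_0\in\mathbb R$, and
$$V(g)=2|\operatorname{Ad}_g^{-1}e|^2,\qquad B(g)=-\sum_i d\pi(\operatorname{Ad}_gz_i)^2\in\mathcal D,$$
where the $z_i$ form a real orthonormal basis of $\mathfrak g_{-1}\subset T_1(G/K)$. As quadratic forms, $B\geq0$ and $|\nabla B|\le CB$.

Along any geodesic, $V$ is a positive combination of real exponentials. So $\log V$ is convex. All derivatives of $V$ are $O(V)$. The origin is a critical point, because $[e,f]=h\perp\mathfrak p'$. Hence $\nu=V-1\geq0$.

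Let $r$ be the distance to the totally geodesic orbit of the origin under $Q$. The Hessian of $V$ at the origin is a positive multiple of $|[y,e]|^2$, so it is positive in the directions normal to this orbit. Thus $\nu\asymp r^2$ for $r\le1$, and $\partial_rV\geq cV$ when $r$ is bounded away from $0$.

The functions $\Psi$ and $B$ are $Q$-equivariant. Integrals of $Q$-invariant functions on $Y$ will be taken over $Q\backslash G'$, with its invariant measure. The usual rules of integration by parts apply.

### 4.2 The upper bound

Let $\|g\|$ be the Hilbert–Schmidt norm of $\operatorname{Ad}_g$.

**Proposition 4.1.** *There are $n_0$ and $\varepsilon_0>0$ with the following property. For each $b\in\mathcal D$ there are $C,k$ such that, for large $t$ and all $z\in\mathfrak g_{-1}$ and $g\in G'$,*
$$\|b\,\ell(\pi(\exp(z)a_tg)1)\|\le C\,t^{n_0}(\|g\|+|z|)^k\exp\big(-t-\varepsilon_0t(\sqrt V-1)\big).$$

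*Proof.* Let $F(z,t,g)$ be the left side multiplied by $\vartheta(a_tg)^{-1/2}$. It has polynomial growth, since $b\ell$ is continuous on $\pi^\infty$. By Kato's inequality, $\mathcal LF\geq0$ wherever $F>0$, where
$$\mathcal L=(t\partial_t)^2+\Delta_Y+t\sum_i\partial^2_{\operatorname{Ad}_gz_i}-t^2V-c_0$$
and the derivatives in the sum act on $z$.

Put $\phi=(A\|g\|^2+|\operatorname{Ad}_g^{-1}z|^2)^k$, with $k$ so large that $F=o(t^k\phi)$ at infinity in the region $t\geq1$. Then $|\nabla_Y\phi|+|\Delta_Y\phi|\le C_k\phi$. For large $A$ we also have $\sum_i\partial^2_{\operatorname{Ad}_gz_i}\phi\le\frac12\phi$.

For $t\geq t_0$, let $\Sigma=t+2\varepsilon_0(t-t_0)(\sqrt V-1)$. The function $\sqrt V$ is convex, and $|\nabla\sqrt V|^2\le C\nu$. So, for small $\varepsilon_0$ independent of $k$,
$$(t\partial_t\Sigma)^2+|\nabla_Y\Sigma|^2\le t^2V-\tfrac12t^2\nu,\qquad \big((t\partial_t)^2+\Delta_Y\big)\Sigma\geq t .$$
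It follows that
$$\mathcal L(\mathrm e^{-\Sigma}\phi)\le\big(-\tfrac12t^2\nu+C_k't\sqrt\nu-\tfrac12t+C_k'\big)\mathrm e^{-\Sigma}\phi<0$$
if $t_0$ is large. Also $\mathcal L(t^k\phi)<0$ for $t\geq t_0$.

Choose $C$ so that $F\le C\mathrm e^{-\Sigma}\phi$ on $t=t_0$. By the maximum principle, $F\le C\mathrm e^{-\Sigma}\phi+\varepsilon t^k\phi$ for every $\varepsilon>0$. Let $\varepsilon\to0$ and take $t\geq2t_0$. The exponent $n_0$ is given by $t^{n_0}=\vartheta(a_t)^{1/2}$. ∎

Apply interior estimates for the Laplacian of $G/K$ on balls of radius $1/(t\sqrt V)$, and use $Q$-equivariance. We find that $\Psi$, $B\Psi$ and each of their derivatives are bounded by
$$C(tV)^k\exp\big(-t-\varepsilon_0t(\sqrt V-1)\big)\tag{4.2}$$
for suitable $C,k$. This justifies the integrations by parts below.

### 4.3 The lower bound

Give $\mathbb R_{>0}\times Y$ the cone metric $dt^2+t^2ds_Y^2$. Let $D$ and $\Delta$ be its gradient and Laplacian, and write $\nabla$ for the gradient on $Y$. By (4.1), the function $\Psi_1=t^{(1-\dim Y)/2}\Psi$ is killed by
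$$P=\Delta-\mathcal V,\qquad \mathcal V=V+t^{-1}B+c_1t^{-2},$$
where $c_1\in\mathbb R$. In the next lemma, $|\cdot|$ is the norm of $H$ and $\|\cdot\|$ is the $L^2$-norm on the cone, taken modulo $Q$.

**Lemma 4.2.** *For each $M\geq2$ there are constants $t_0,c>0$, a $Q$-invariant function $0\le\omega\le1$ on $Y$, and a function $p_1:\mathbb R_{>0}\to(0,M)$ with $p_1(0+)=M$ and $p_1(t)=O(1/t)$, such that the following holds. For large $\tau$, put*
$$p(t)=p_1(t/\tau),\qquad \varphi=t+\int_0^tp-t\omega .$$
*Then*
$$\|\mathrm e^{\varphi}P\mathrm e^{-\varphi}\Phi\|\geq c\,\|t^{-3/2}\Phi\|$$
*for every smooth $Q$-equivariant function $\Phi$ which has compact support in $t\in(t_0,\infty)$ and decreases on $Y$ as in (4.2).*

*Proof.* *The weight.* Let $\phi_0$ be a smooth concave nondecreasing function, equal to $x$ near $x=0$ and constant for $x\geq\varepsilon'$. Put
$$\omega=\tfrac14\phi_0(r^2)+\varepsilon'(1-V^{-1/2})^2 .$$
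All derivatives of $\omega$ are bounded, and $\omega-\frac14r^2$ vanishes to fourth order at $r=0$. Given a small $\varepsilon$, we can choose $\varepsilon'$ so that
$$\omega\le\varepsilon,\qquad|\nabla\omega|\le\varepsilon,\qquad \operatorname{Hess}\omega\le\tfrac12+\varepsilon,\qquad \nabla\omega\cdot\nabla V\geq\frac{c\,\nu}{1+\sqrt\nu}.\tag{4.3}$$
Since $\omega\geq0$, the bound on the Hessian gives $|\nabla\omega|^2\le(1+2\varepsilon)\omega$.

For a large constant $L$, chosen below, let $p_1$ be a solution with values in $(0,M)$ of
$$-tp'=\frac{p\,(1-p/M)}{(1+p)^2(1+L\sqrt p)}.\tag{4.4}$$
Then $p_1$ decreases from $M$ to $0$, and $tp_1$ increases to a finite limit. The function $p$ satisfies the same equation. For large $\tau$ we have $p(t_0)\geq1$, so $tp\geq t_0$ for $t\geq t_0$.

Put $\mu=\sqrt{p+\nu}$ and $\bar\mu=\min(\mu,1)$. Note that $\bar\mu^2\geq1/t$. The constants below do not depend on $\tau$ or $t_0$.

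*The commutator identity.* We have $\mathrm e^\varphi P\mathrm e^{-\varphi}=\mathsf S+\mathsf A$, where
$$\mathsf S=\Delta+|D\varphi|^2-\mathcal V,\qquad \mathsf A=-2D\varphi\cdot D-\Delta\varphi .$$
Let $m=2/(1+2C_1\mu)$, with $C_1\geq1$ chosen below, and let $\eta=m/(2t)$. Write $\mathsf S+\mathsf A=(\mathsf S-\eta)+(\mathsf A+\eta)$ and integrate by parts in the cross term. This gives
$$\|(\mathsf S+\mathsf A)\Phi\|^2\geq\|(\mathsf A+\eta)\Phi\|^2+\int t^{-1}\mathcal Q,\tag{4.5}$$
where
$$\begin{aligned}t^{-1}\mathcal Q={}&4\operatorname{Hess}\varphi(D\Phi,D\Phi)-2\eta|D\Phi|^2+2\big\langle\big((D\varphi\cdot D+\eta)(|D\varphi|^2-\mathcal V)\big)\Phi,\Phi\big\rangle\\&+(\Delta\eta-\Delta^2\varphi-2D\varphi\cdot D\eta-2\eta^2)|\Phi|^2 .\end{aligned}$$
Put $\varphi_t=1+p-\omega$. The last coefficient equals $t^{-2}(m\varphi_t-\frac12m^2+O(\bar\mu))$. Since $m=2+O(\bar\mu)$, this is $O(t^{-2}\bar\mu)$.

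The Hessian of $\varphi$ has no mixed terms. It equals $p'$ in the radial direction and $t^{-1}\mathcal G$ in the angular directions, where $\mathcal G=\varphi_t-\operatorname{Hess}\omega$. Moreover,
$$|D\varphi|^2-V=2p+p^2-\tilde\nu,\qquad \tilde\nu=\nu+2(1+p)\omega-\omega^2-|\nabla\omega|^2,$$
and $\nu\le\tilde\nu\le C\nu$. Therefore
$$\mathcal Q=(4tp'-m)|\partial_t\Phi|^2+\big(4tp'\varphi_t^2+m(2p+p^2)+O(\bar\mu/t)\big)|\Phi|^2+\mathcal K-m\mathcal Z,$$
where
$$\begin{aligned}\mathcal Z&=t^{-2}|\nabla\Phi|^2+t^{-1}\langle B\Phi,\Phi\rangle+\tilde\nu|\Phi|^2,\\ \mathcal K&=4t^{-2}\mathcal G(\nabla\Phi)+2t^{-1}\langle(\varphi_tB+\nabla\omega\cdot\nabla B)\Phi,\Phi\rangle+\big(4\mathcal G(\nabla\omega)+2\nabla\omega\cdot\nabla V\big)|\Phi|^2 .\end{aligned}$$

*Positivity.* For small $\mu$, each of the three terms of $\mathcal K$ is at least $2-O(\mu)$ times the corresponding term of $\mathcal Z$. For the third term, note that $\tilde\nu=\nu+\frac14r^2+O(\mu r^2)$, while the coefficient in $\mathcal K$ is $2\nu+\frac12r^2+O(\mu r^2)$. For all $\mu$, each term of $\mathcal K$ is at least $c/(1+\mu)$ times the corresponding term of $\mathcal Z$, by (4.3).

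Both statements remain true after subtracting $36t^{-2}|\nabla\omega|^2|\nabla\Phi|^2$. So we can choose $C_1$, independently of $L$, such that
$$\mathcal K-36t^{-2}|\nabla\omega|^2|\nabla\Phi|^2\geq\alpha\mathcal Z,\qquad \alpha=\frac2{1+C_1\mu}.$$
For large $L$ we have $m-4tp'\le3$. The formula for $\mathsf A$ gives
$$3|\partial_t\Phi|^2\le9|(\mathsf A+\eta)\Phi|^2+36t^{-2}|\nabla\omega|^2|\nabla\Phi|^2+O(t^{-2})|\Phi|^2 .$$
Hence, if $t_0\geq9$, the right side of (4.5) is at least $\int t^{-1}(\Theta-C\bar\mu/t)|\Phi|^2$. Here, by (4.4),
$$\Theta=(\alpha-m)\nu+2mp-\frac{4p}{1+L\sqrt p}.$$

We claim that $\Theta\geq c\bar\mu p$ for large $L$. Put $x=C_1\mu$, so that $\alpha-m=\frac{2x}{(1+x)(1+2x)}$. There are three cases.

- If $\nu\le30p$, then $2mp\geq4p/(1+12C_1\sqrt p)$. For $L\geq13C_1$ we get $\Theta\geq cp^{3/2}$.
- If $\nu\geq30p$ and $x\le1$, then $(\alpha-m)\nu\geq10xp$ and $2mp\geq4p-8xp$. So $\Theta\geq2xp$.
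- If $\nu\geq30p$ and $x\geq1$, then $(\alpha-m)\nu\geq1/(6C_1^2)$. The negative term of $\Theta$ is at most $4\sqrt M/L$ in size, which is less than half of this for large $L$.

This proves the claim. Since $1/t\le p/t_0$, the error $C\bar\mu/t$ is absorbed for large $t_0$. Finally, $t^{-1}\bar\mu p\geq t^{-3}$. ∎

**Proposition 4.3.** *There are a constant $n_1$, a sequence $t\to\infty$, and elements $y=y(t)\in\mathfrak p'$ with $|y|\le t^{-1/2}\log t$, such that*
$$\|\ell(\pi(a_t\exp y)1)\|\geq t^{-n_1}\mathrm e^{-t}.$$

*Proof.* Suppose not. Every point of $Y$ is a $Q$-translate of some $\exp y$ with $y\in\mathfrak p'$ and $2|y|=r$. By (4.2), the region $r\geq t^{-1/2}\log t$ is negligible. So the $L^2$-norm of $\mathrm e^t\Psi(t,\cdot)$ is $O(t^{-\infty})$. By interpolation with (4.2), the same holds for its $t$-derivative.

The function $\mathrm e^{\varphi-t}$ grows at most polynomially. We may therefore apply Lemma 4.2 to $\mathrm e^\varphi\Psi_1$, cut off near $t=t_0$ only. The left side is then bounded independently of $\tau$. Letting $\tau\to\infty$, we find that $t^{-3/2}\mathrm e^{Mt}\Psi_1$ is square integrable at infinity, for every $M$.

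Now let $\Psi_2=t^{1/2}\Psi$, with norms and inner products taken over $Y$. We have
$$\Psi_2''=A(t)\Psi_2,\qquad A(t)=V+t^{-1}B+t^{-2}(c_0-\tfrac14-\Delta_Y).$$
For large $t$ the operator $A(t)$ is nonnegative. So $n(t)=\|\Psi_2\|^2$ is convex, and hence decreasing.

The energy $\mathcal E=\langle A\Psi_2,\Psi_2\rangle-\|\Psi_2'\|^2$ tends to $0$, and $\mathcal E'=\langle A'\Psi_2,\Psi_2\rangle\le Ct^{-3}n$. So $\mathcal E\geq-Ct^{-2}n$. Wherever $n>0$,
$$(\log n)''=\frac{4\|\Psi_2'\|^2+2\mathcal E}{n}-\frac{n'^2}{n^2}\geq-2Ct^{-2}.$$
Thus either $n$ decays at most exponentially, or $n=0$ for large $t$. The first case has been excluded.

So $\ell(\pi(g)1)$ vanishes on an open subset of $G$. Differentiating at one point $g$ of this subset, we see that $\ell$ kills the dense subspace $\pi(g)(U/I)$. This contradicts $\ell\neq0$. ∎

### 4.4 Localization

For $y\in\mathfrak p_0$ and $u\in\mathcal U$, regard $u^{(t)}$ as a vector in $U/I\subset\pi^\infty$, and put
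$$\Lambda_{t,y}(u)=\mathrm e^{\,t-2t(h,y)}\,\ell\big(\pi(a_t\exp y)\,u^{(t)}\big).$$
We show that these maps concentrate at the point $\xi=e+h-f=\operatorname{Ad}(\exp(-f))e$.

**Proposition 4.4.** *Let $b\in\mathcal D$, $u\in\mathfrak m_\xi^k$ and $C>0$. Then $\|b\Lambda_{t,y}(u)\|=O(t^{n_0-k/5})$, uniformly for $|y|\le Ct^{-1/2}\log t$.*

*Proof.* First let $k=0$. Apply Proposition 4.1 and interior estimates on the ball of radius $1/t$ around $a_t\exp(y)K$. This bounds $b\Lambda(x^m)$ for $x\in\mathfrak p$. These powers span $\mathcal U$ over $\mathbb C[\hbar]$.

Assume the statement for $k$, and let $u\in\mathfrak m_\xi^k$. Write $\approx$ for an equality which holds up to $O(t^{n_0-k/5-1/2}\log t)$ after applying any $b\in\mathcal D$. Put $\tilde x=x-(\xi,x)$.

We have $\Lambda(\hbar u)\approx0$. Since $[x,u]\in\hbar\mathfrak m_\xi^k$, we also have $\Lambda(xu)\approx\Lambda(ux)$. For $x\in\mathfrak n$,
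$$\Lambda(xu)=\chi(\operatorname{Ad}_{\exp y}x)\Lambda(u)\approx(\xi,x)\Lambda(u).$$
For $x\in\mathfrak g_{-1}$, we have $\Lambda(xu)=t^{-1/2}(\operatorname{Ad}_{\exp y}x)\Lambda(u)\approx0$. The same arguments apply to right multiplication by $\rho(\mathfrak n')$. So $\Lambda(\tilde xu)\approx0$ for all $x\in\mathfrak n'+\rho(\mathfrak n')$.

It remains to treat $x\in\mathfrak p_0$. Let $\partial_x$ be the derivative along $x$ in the variable $2ty$. Then
$$\partial_x\Lambda(u)\approx\Lambda(\tilde xu),\qquad \partial_x^2\Lambda(u)\approx\Lambda(\tilde x^2u).$$
In an orthonormal basis of $\mathfrak p$, the Casimir element is $\sum x_i^2=\sum\tilde x_i^2+2\tilde\xi$, since $(\xi,\xi)=0$. Multiplication by it multiplies $\Lambda(u)$ by $O(t^{-2})$. Hence
$$P_0\Lambda(u)\approx0,\qquad P_0=\Delta_{\mathfrak p_0}+2\partial_h .$$

The semigroup $\exp(sP_0)$ is convolution with a translated Gaussian. For compactly supported $\phi$, the identity $\phi=\exp(sP_0)\phi-\int_0^s\exp(s'P_0)P_0\phi\,ds'$ therefore gives
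$$\sup|\nabla\phi|\le C\big(s^{-1/2}\sup|\phi|+s^{1/2}\sup|P_0\phi|\big).$$
Apply this with $s=t^{1/2}$ to $b\Lambda(u)$, multiplied by a cutoff at the scale $|2ty|\sim t^{1/2}\log t$. We get $\|b\Lambda(\tilde xu)\|=O(t^{n_0-k/5-1/4}\log t)$. This proves the statement for $k+1$. ∎

## 5 Positivity of twisted traces

### 5.1 Construction of the trace

**Proposition 5.1.** *There is a nonzero nonnegative twisted trace $T$ on $\mathcal W_I$ with $T(\iota a)=T(a)$ for all $a$.*

*Proof.* Let $t$ and $y=y(t)$ be as in Proposition 4.3. For $u\in\mathcal U$, put
$$\Xi_t(u)=\frac{\Lambda_{t,y}\big(\operatorname{Ad}(\exp(-y)\exp(-f))u\big)}{\|\Lambda_{t,y}(1)\|},\qquad \Omega_t=\Xi_t(1).$$
By Propositions 4.3 and 4.4, $\|b\,\Xi_t(u)\|=O(t^{n_0+n_1-k/5})$ for $u\in\mathfrak m_e^k$. The exponent does not depend on $b\in\mathcal D$. So (3.3) gives
$$\|b\Omega_t\|=O(t^\varepsilon)\qquad\text{for all }b\in\mathcal D,\ \varepsilon>0 .\tag{5.1}$$

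Substitute $\mathbf y=2\operatorname{Ad}(\exp f)y$ for the formal variables of Section 2.3. We may then apply $\Xi_t$ to identities in $\mathcal R$ by truncating them. The resulting errors are smaller than any prescribed power of $t$, and we omit them.

In $\mathrm{SL}_2$ we have $\exp(f)\exp(-e)=\exp(e)\jmath$. Also $\rho(y)=-y$ and $\rho(f)=-e$. Therefore
$$\operatorname{Ad}(\exp(-y)\exp(-f))\circ\Gamma\circ\rho_e=\rho\circ\operatorname{Ad}(\exp(-y)\exp(f)).$$
The automorphisms $\operatorname{Ad}\exp(\pm f)$ preserve $\mathfrak n_\chi$. They fix the elements of $\mathfrak g_{-1}$, and the truncations of elements of $\mathcal C_d$, modulo $\mathfrak n_\chi\mathcal U\cap\mathcal U\mathfrak n_\chi$. It now follows from (2.1) and (3.2) that $\Xi_t$ kills $\mathfrak n_\chi\mathcal R+\mathcal R\,\Gamma(\mathfrak n_\chi)$. For the same reason, if $z\in\mathfrak g_{-1}$ and $\hat w\in\mathcal C_d$ has class $w$, then
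$$\Xi_t(zu)=t^{-1/2}z\,\Xi_t(u),\qquad \Xi_t(\hat wu)=t^{-d/2}w\,\Xi_t(u),\qquad \Xi_t\big(u\,\Gamma\rho_e(\hat w)\big)=t^{-d/2}w^*\Xi_t(u).$$
By repeated use of Lemma 2.3(2), together with (5.1), we get $\|\Xi_t(u)\|=O(t^{-k/2+\varepsilon})$ for $u\in\mathsf F^k$.

Let $w\in\mathcal W_{\le d}$. By Lemma 2.2, it is the class of some $\hat w\in\mathcal C_d$ for which $\rho_e(\hat w)$ is good. By Lemma 2.3(1),
$$(w^*-\rho_e(w))\Omega_t=t^{d/2}\,\Xi_t\big(\Gamma\rho_e(\hat w)-\rho_e(\hat w)\big)=O(t^{-1/2+\varepsilon}).\tag{5.2}$$

Define $T_t(a)=\langle a\Omega_t,\Omega_t\rangle$ for $a\in\mathcal W_I$. For $a,b\in\mathcal W_I$, the operator $a$ commutes with $b^*$. So (5.1) and (5.2) give
$$\langle a\Omega_t,b\Omega_t\rangle=\langle b^*\Omega_t,a^*\Omega_t\rangle=T_t(a\rho_e(b))+o(1).\tag{5.3}$$
Taking $a=1$ shows that $\overline{T_t(b)}=T_t(\rho_e(b))+o(1)$. Conjugating (5.3), we then obtain
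$$T_t(b\rho_e(a))=T_t(\rho_e(a)s(b))+o(1).$$
Thus $T_t$ tends to zero on every element of the form $ab-bs(a)$.

By (W3), the span of these elements has a finite-dimensional complement. Let $c_t$ be the norm of the restriction of $T_t$ to this complement. Since $T_t(1)=1$, the numbers $c_t$ are bounded away from zero for large $t$. So a subsequence of $T_t/c_t$ converges pointwise to a nonzero twisted trace $T$. It is nonnegative by (5.3). Finally, $T(\iota a)=T(a)$ because $\iota\Omega_t=\Omega_t$. ∎

### 5.2 Proof of Theorem 1.1

By Proposition 3.3 we may take $\iota=1$. This proves (1). If $\mathcal W_I$ is a domain, it is simple by Lemma 2.1, so $T$ is positive.

Suppose that $U/I$ is a quantization of $\mathbb C[\mathbb O]$, and let $\iota$ be the unit of a simple factor of $\mathcal W_I$. The kernel of $\mathcal W\to(1-\iota)\mathcal W_I$ has an associated variety which misses a component of $S\cap\overline{\mathbb O}$. By Proposition 3.3, this kernel acts nontrivially on $H_0$. Hence so does $\iota$.

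Proposition 5.1 now gives a nonzero nonnegative trace whose form has kernel exactly $(1-\iota)\mathcal W_I$. The sum of these traces over all $\iota$ is positive. ∎

The argument also shows that in the last case $\mathcal W_I$ acts faithfully on $H_0$.

### 5.3 Proof of Theorem 1.2

Let $\mathcal A$ be the canonical quantization of $\mathbb C[\mathbb O]$, and let $I$ be the kernel of $U\to\mathcal A$. We use the following results.

- The quantization $\mathcal A$ is even. So $I$ is stable under the antiautomorphism $x\mapsto-x$ [LMM].
- The ideal $I$ is maximal [LMM, MM].
- Every irreducible Harish-Chandra bimodule annihilated by $I$ on both sides is unitary [DM, Theorem 1.1].

The cokernel of $U/I\to\mathcal A$ is supported on the boundary of $\mathbb O$. Since $I$ is maximal, it is zero. So $U/I$ is a quantization of $\mathbb C[\mathbb O]$ with a positive trace. By Theorem 1.1, $\mathcal W_I$ has a positive trace $T$. It remains to make $T$ even.

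Let $\sigma$ be the $\mathbb C[\hbar]$-linear antiautomorphism of $\mathcal U$ given by $\sigma(x)=-\mathrm i^jx$ on $\mathfrak g_j$. It preserves $\mathfrak n_\chi$ and $\mathcal C_d$, and the induced map on $U$ preserves $I$.

Suppose that $\hat w\in\mathcal C_d$ has zero class in $\mathcal W_I$, and let $u$ be its truncation. Then $\sigma(u)^{(1)}\in I+U\mathfrak n_\chi$. By (3.2), the class of $\sigma(\hat w)$ has zero adjoint on $H_0$. By faithfulness, this class is zero. So $\sigma$ descends to an antiautomorphism of $\mathcal W_I$.

We have $\sigma^2=s$ and $\sigma\rho_e=\rho_e\sigma^{-1}$. By Lemma 2.1, both $\sigma$ and $\rho_e$ preserve the filtration. The map $\operatorname{gr}\sigma$ equals $\mathrm i^d$ on $\mathbb C[S\cap\overline{\mathbb O}]$, and hence on its normalization.

The functional $T\circ\sigma$ is again a twisted trace. It is positive, since $\sigma(a\rho_e(a))=b\rho_e(b)$ for $b=\sigma\rho_e(a)$. Thus $T+T\circ\sigma$ is positive and $\sigma$-invariant. By Section 2.1, its restrictions to the simple factors of $\mathcal W_I$ give the required star-products. ∎

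### 5.4 Examples

**Example 5.2.** Let $\mathcal W_\lambda$ be the central quotient of $\mathcal W$ with infinitesimal character $\lambda$, and let $W$ be the Weyl group. Suppose that
$$-\bar\lambda\in W\lambda,\qquad |\operatorname{Re}\langle\lambda,\alpha^\vee\rangle|<1\quad\text{for all roots }\alpha .$$
Contract $\operatorname{Re}\lambda$ linearly to zero. Along this path the central quotient of $U$ remains simple and Hermitian, and it ends at a unitary principal series. So it is unitary throughout. By Theorem 1.1, $\mathcal W_\lambda$ has a positive trace for every nilpotent $e$. The same holds for every other $\lambda$ at which the central quotient of $U$ is unitary.

**Example 5.3.** Let $\mathfrak g$ be simple and simply laced, and let $e$ be subregular. Then the $\mathcal W_\lambda$ are the quantized Kleinian singularities. For $\mathfrak g=\mathfrak{sl}_n$, the coordinates of $\lambda$ are the roots of the polynomial $P$ of [EKRS]. The conditions of Example 5.2 say that these roots are symmetric about the imaginary axis and lie in the strip $|\operatorname{Re}x|<\frac12$.

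For $n=3$ and $e=E_{13}$ we have $\rho_e(E_{12})=-E_{23}$. This is the conjugation $\rho_-$, for which [EKRS] finds a unique positive trace. In types D and E, Example 5.2 gives positive traces on the analogous region.

**Example 5.4.** The Slodowy varieties of $E_8$ include a four-dimensional isolated singularity with trivial local fundamental group which is not a minimal orbit closure [BBFJLS]. It is not a quotient singularity. By Theorem 1.2, it has an even unitary short star-product.

## References

[BV] D. Barbasch, D. Vogan, The local structure of characters, *J. Funct. Anal.* 37 (1980), 27–55.

[BPR] C. Beem, W. Peelaers, L. Rastelli, Deformation quantization and superconformal symmetry in three dimensions, *Comm. Math. Phys.* 354 (2017), 345–392.

[BBFJLS] G. Bellamy, C. Bonnafé, B. Fu, D. Juteau, P. Levy, E. Sommers, A new family of isolated symplectic singularities with trivial local fundamental group, *Proc. London Math. Soc.* 126 (2023).

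[DM] D. Davis, L. Mason-Brown, Hodge theory, intertwining functors, and the Orbit Method for real reductive groups, arXiv:2503.14794.

[DG] M. Dedushenko, D. Gaiotto, Algebras, traces, and boundary correlators in $\mathcal N=4$ SYM, arXiv:2009.11197.

[DPY] M. Dedushenko, S. Pufu, R. Yacoby, A one-dimensional theory for Higgs branch operators, *J. High Energy Phys.* 2018, no. 3, 138.

[Es] L. Escauriaza, Carleman inequalities and the heat operator, *Duke Math. J.* 104 (2000), 113–127.

[EKRS] P. Etingof, D. Klyuev, E. Rains, D. Stryker, Twisted traces and positive forms on quantized Kleinian singularities of type A, *SIGMA* 17 (2021), 029.

[ESc] P. Etingof, T. Schedler, Poisson traces and D-modules on Poisson varieties, *Geom. Funct. Anal.* 20 (2010), 958–987.

[ES] P. Etingof, D. Stryker, Short star-products for filtered quantizations, I, *SIGMA* 16 (2020), 014.

[FH] R. Froese, I. Herbst, Exponential bounds and absence of positive eigenvalues for $N$-body Schrödinger operators, *Comm. Math. Phys.* 87 (1982), 429–447.

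[Ga] D. Gaiotto, Sphere quantization of Higgs and Coulomb branches and analytic symplectic duality, arXiv:2307.12396.

[GHRWZ] D. Gaiotto, J. Hilburn, J. Redondo-Yuste, B. Webster, Z. Zhou, Twisted traces on abelian quantum Higgs and Coulomb branches, arXiv:2308.15198.

[GW] D. Gaiotto, E. Witten, S-duality of boundary conditions in $\mathcal N=4$ super Yang–Mills theory, *Adv. Theor. Math. Phys.* 13 (2009), 721–896.

[GG] W. L. Gan, V. Ginzburg, Quantization of Slodowy slices, *Int. Math. Res. Not.* 2002, 243–255.

[Gi] V. Ginzburg, Harish-Chandra bimodules for quantized Slodowy slices, *Represent. Theory* 13 (2009), 236–271.

[K1] D. Klyuev, Positive traces on quantized abelian Coulomb branches, arXiv:2510.25021.

[K2] D. Klyuev, Residue construction of quantized Coulomb branches, arXiv:2608.01379.

[KV] D. Klyuev, J. Vulakh, Positive traces on certain SL(2) Coulomb branches, arXiv:2507.19447.

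[KL] G. Krause, T. Lenagan, *Growth of algebras and Gelfand–Kirillov dimension*, revised ed., Amer. Math. Soc., 2000.

[Kr] P. Kronheimer, Instantons and the geometry of the nilpotent variety, *J. Differential Geom.* 32 (1990), 473–490.

[LM] E. Lapid, Z. Mao, A conjecture on Whittaker–Fourier coefficients of cusp forms, *J. Number Theory* 146 (2015), 448–505.

[L1] I. Losev, Quantized symplectic actions and W-algebras, *J. Amer. Math. Soc.* 23 (2010), 35–59.

[L2] I. Losev, Finite-dimensional representations of W-algebras, *Duke Math. J.* 159 (2011), 99–143.

[LMM] I. Losev, L. Mason-Brown, D. Matvieievskyi, Unipotent ideals and Harish-Chandra bimodules, arXiv:2108.03453.

[MM] L. Mason-Brown, D. Matvieievskyi, Unipotent ideals for spin and exceptional groups, *J. Algebra* 615 (2023).

[MW] C. Mœglin, J.-L. Waldspurger, Modèles de Whittaker dégénérés pour des groupes $p$-adiques, *Math. Z.* 196 (1987), 427–452.

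[NV] P. Nelson, A. Venkatesh, The orbit method and analysis of automorphic forms, *Acta Math.* 226 (2021), 1–209.

[XZ] C. Xu, Z. Zhuang, Open problems in K-stability of Fano varieties, arXiv:2601.15576.

[Z] K. Zhang, Analytical traces on Coulomb branches of quiver gauge theories, arXiv:2510.20045.
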